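\documentclass[11pt]{article}
\usepackage{amsfonts,latexsym,amsmath,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\ld}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\def\pf{\noindent{\bf Proof.\quad}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{Bubbling along closed sets and stationary harmonic maps with singular sets of codimension two}
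\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $n\ge3$, we prove that every compact null subset of an $(n-2)$-plane is the singular set of a stationary harmonic map, either (i) from a ball with a smooth, almost Euclidean metric into the round sphere $\Sp^2$, or (ii) from a Euclidean ball into a closed smooth manifold. Hence the partial regularity theorems of Evans and Bethuel are optimal, and the expected bound $n-3$ for the dimension of the singular set is false. We also show that smooth harmonic maps into a fixed closed manifold can bubble along any prescribed compact subset of such a plane. Their weak limit can be non-stationary and can have a singular set of positive $(n-2)$-dimensional measure.
\end{abstract}

\section{Introduction}

When the elastic constants in the Oseen--Frank theory are equal, an equilibrium of a nematic liquid crystal is a harmonic map into $\Sp^2$, and its defects are the singular points of that map. In dimension three, an energy minimizer has only point defects. This paper concerns the size of the defect set of an equilibrium that balances the elastic forces but need not minimize the energy.

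Let $B\subset\R^n$ be the open unit ball, $g$ a smooth metric on $\overline B$, and $(N,h)\subset\R^L$ a closed smooth Riemannian manifold with second fundamental form $A$. A map $u\in H^1(B,N)$ is weakly harmonic if it is a weak solution of
\begin{equation}\label{HM}
\Delta_gu+A(u)(\nabla u,\nabla u)=0,
\end{equation}
the Euler--Lagrange equation of $\int_B\frac12|du|^2\,dv_g$. Its singular set $\sing(u)$ is the complement in $B$ of the largest open set on which $u$ agrees a.e.\ with a smooth map.

In dimension two, weakly harmonic maps are smooth by H\'elein \cite{H}. A sequence of them with bounded energy concentrates at finitely many points, these points are removable for the limit, and the lost energy is carried by harmonic spheres \cite{SaU,Parker,DT}. Huang and Wang \cite{HW} carried this bubbling analysis up to the boundary, for approximate harmonic maps under weak or strong anchoring. For $n\ge3$, a weakly harmonic map can be discontinuous everywhere, by Rivi\`ere \cite{R95}, and the theory is built on the following class.

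\begin{definition}
A weakly harmonic map $u$ is stationary if
\begin{equation}\label{stat}
\int_B\big\langle \tfrac12|du|^2g-u^*h,\nabla Z\big\rangle\,dv_g=0\qquad\mbox{for all }Z\in C_c^\infty(B,\R^n).
\end{equation}
\end{definition}

Smooth harmonic maps and energy minimizers are stationary. Evans \cite{Evans}, for spheres, and Bethuel \cite{B}, for all targets, proved that every stationary harmonic map satisfies
\begin{equation}\label{EB}
\cH^{n-2}(\sing(u))=0.
\end{equation}
For minimizers, Schoen and Uhlenbeck \cite{SU} obtained the much stronger bound $\dim\sing(u)\le n-3$. Lin \cite{Lin} proved the bound $n-4$ for stationary maps into targets without harmonic two-spheres, and Naber and Valtorta \cite{NV} proved that the singular strata are rectifiable. As for sequences, Lin \cite{Lin} showed that the energy concentrates on an $(n-2)$-rectifiable set, and the energy identity is due to Lin and Rivi\`ere \cite{LR} for spheres and to Naber and Valtorta \cite{NV2} in general. To our knowledge, two basic questions have remained open; see \cite{Lin,R02} for background.

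\begin{itemize}
\item[(Q1)] Is $\dim\sing(u)\le n-3$ for every stationary harmonic map? In particular, are the singular points isolated when $n=3$?
\item[(Q2)] Is a weak limit of smooth harmonic maps stationary? Does it at least satisfy \eqref{EB}?
\end{itemize}

By the blow-up formula of Li and Tian \cite{LT}, the limit in (Q2) is stationary exactly when the concentration set, with its multiplicity, is a stationary varifold. Ding, Li and Li \cite{DLL} showed that this can fail if the maps of the sequence are only assumed to be stationary.

We answer both questions in the negative. Write points of $\R^n$ as $X=(x,y)\in\R^2\times\R^{n-2}$, and identify $\R^{n-2}$ with $\{0\}\times\R^{n-2}$.

\begin{theorem}\label{main1}
Let $n\ge3$, and let $K\subset B\cap\R^{n-2}$ be any compact set with $\cH^{n-2}(K)=0$. Then every $C^\infty$-neighborhood of the Euclidean metric on $\overline B$ contains a metric $g$ for which there is a stationary harmonic map $u$ from $(B,g)$ into the round sphere $\Sp^2$ with
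$$\sing(u)=K.$$
\end{theorem}

We add some comments.

\smallskip\noindent
(1) The Hausdorff dimension of $\sing(u)$ can be any number in $[0,n-2]$. For compact subsets of a plane, \eqref{EB} is the only restriction. When $n=3$, the singular set can be a Cantor set of dimension one.

\smallskip\noindent
(2) Every tangent map of our $u$ is constant, by \eqref{limit-shape}. All the rescaled energy goes into bubbles, which is why dimension reduction does not detect these singularities.

\smallskip\noindent
(3) The map $u$ is smooth near $\pa B$, so it satisfies a strong anchoring condition with smooth data. For $w>\max_{\pa B}|\pa_\nu u|$ it also satisfies the weak anchoring condition of \cite{HW} with strength $w$ and the smooth data $(1-w^{-2}|\pa_\nu u|^2)^{1/2}u+w^{-1}\pa_\nu u$.

\medskip
The proof starts from the map that is given in stereographic coordinates by
$$\zeta+\frac{\ld(y)}{\zeta},\qquad\zeta=x_1+ix_2 .$$
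On each slice it is holomorphic and carries a bubble of size $\ld(y)$. We let $\ld$ tend to a function that vanishes exactly on $K$, and so fast that its derivatives are almost as small as the function itself. There are three steps. First, we use the classical factorization of the Jacobi operator of a holomorphic map to correct the map to all orders. Its tension field is then small in every $C^k$-norm, however thin the bubbles are (Theorem \ref{formal}). A symmetry removes the one obstruction that arises, and no equation is imposed on $\ld$. Second, we make the map exactly harmonic in a tube that contains the bubbles and the branch points (Theorem \ref{exact}). Third, outside this tube each slice of the map is a diffeomorphism onto its image, and the remaining tension is canceled by changing the metric (Lemma \ref{domain}).

The tension can also be absorbed by the target. This keeps the domain flat and gives a whole sequence of smooth harmonic maps into one manifold. Below, $\pa K$ is the boundary of $K$ in $\R^{n-2}$, and $\mathbb T^m=\R^m/(8\mathbb Z)^m$.

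\begin{theorem}\label{main2}
Let $n\ge3$, let $K\subset B\cap\R^{n-2}$ be any compact set, and give $B$ the Euclidean metric. Then every $C^\infty$-neighborhood of the product metric on $N=\mathbb T^{n+1}\times\Sp^2$ contains a metric $h$ for which there are smooth harmonic maps $U_k:\overline B\to(N,h)$ that converge to a weakly harmonic map $U$, weakly in $H^1$ and smoothly on compact subsets of $\overline B\setminus K$, with the following properties:
\begin{itemize}
\item[(i)] $\frac12|dU_k|^2dX\rightharpoonup\frac12|dU|^2dX+4\pi\,\cH^{n-2}|_K$ as measures;
\item[(ii)] $\sing(U)=\pa K$;
\item[(iii)] $U$ is stationary if and only if $\cH^{n-2}(K)=0$.
\end{itemize}
\end{theorem}

If $K$ is a null set, then $\pa K=K$. This answers (Q1) on a Euclidean domain, even among strong limits of smooth harmonic maps. If $K$ is nowhere dense and has positive measure, then $U$ is not stationary and violates \eqref{EB}. This answers both parts of (Q2). Our metrics are smooth but not real analytic, and we do not settle either question when the domain and the target are both analytic.

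Bubbles of varying size along a line appear in the dipole constructions of \cite{BCL,R95}, and in the degree zero singularities of Hardt, Lin and Poon \cite{HLP}. The idea of fitting a smooth target metric to a desired harmonic map or flow was used by White \cite{White} and Topping \cite{Topping}. Simon \cite{Simon} and Liu \cite{Liu} perturbed smooth metrics to obtain minimal submanifolds with prescribed closed singular sets. Theorem \ref{main1} is an analogue of their results, but here the singular set exceeds the dimension allowed for minimizers.

Section 2 contains the linear analysis on slices. Sections 3 and 4 carry out the first two steps above, and section 5 describes the limit as the bubbles pinch off. Theorems \ref{main1} and \ref{main2} are proved in sections 6 and 7.

\section{Some lemmas for a family of holomorphic maps}

Put $Y=\mathbb T^{n-2}$, $D=\{x\in\R^2:|x|\le4\}$ and $M=D\times Y$, with the flat metric. We regard $\{|X|\le2\}$ as a subset of $M$. Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

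Fix constants $A_{\beta,\ve}$. A {\it scale} is a smooth function $\ld:Y\to(0,\ld_0]$ such that
\begin{equation}\label{scale}
|\pa_y^\beta\ld|\le A_{\beta,\ve}\,\ld^{1-\ve}\qquad\mbox{for all multi-indices $\beta$ and all }0<\ve\le1 .
\end{equation}
The number $\ld_0\le\frac14$ will be decreased finitely many times. Each function below is a family of functions, one for each scale. {\it Constants may depend on $n$, on the $A_{\beta,\ve}$ and on the indices in an estimate, but never on the scale or on $\ld_0$.} Set
$$R=(|x|^2+\ld(y)^2)^{1/2},\qquad\rho=\ld(y)^{1/4}.$$
For an integer $a$, we write $f\in\cS^a$ if $f$ is smooth on $M$ and
$$|\pa_x^\alpha\pa_y^\beta f|\le C_{\alpha,\beta,\ve}\,\ld^{-\ve}R^{a-|\alpha|}\qquad\mbox{for all $\alpha,\beta$ and }0<\ve\le1,$$
and we put $\cS^\infty=\bigcap_a\cS^a$. By \eqref{scale}, the class $\ld\cS^a$ is described by the same estimates with $\ld^{1-\ve}$ in place of $\ld^{-\ve}$. We have $\zeta,\ld,R\in\cS^1$ and
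$$\cS^a\cS^b\subset\cS^{a+b},\quad\nabla_x\cS^a\subset\cS^{a-1},\quad\nabla_y\cS^a\subset\cS^a,\quad\ld\cS^a\subset\cS^{a+1}\subset\cS^a .$$
The derivative rules hold for $\ld\cS^a$ as well. The point of the definition is that derivatives in $y$ cost no power of $R$. An element of $\cS^a$ that vanishes on $\{R<r\}$, for a fixed $r>0$, belongs to $\cS^\infty$.

\begin{lemma}\label{cauchy}
Let $b\ge-3$, and let $f\in\cS^b$ be complex valued and either even or odd in $x$. If $b=-3$, assume that $f$ is odd. Then there is $F\in\cS^{b+1}$, of the opposite parity, with $\pa_{\bar\zeta}F=f$ for $|x|\le1$. The same holds with $\pa_\zeta$ in place of $\pa_{\bar\zeta}$.
\end{lemma}

\pf Let $t_j=2^j\ld(y)$, and write $\chi(|x|)f=\sum_{j\ge0}f_j$, where
$$f_0=\chi(|x|/t_0)\chi(|x|)f,\qquad f_j=\big(\chi(|x|/t_j)-\chi(|x|/t_{j-1})\big)\chi(|x|)f\quad(j\ge1).$$
Near a given $y$, at most $C\log(1/\ld)$ terms are nonzero. The function $f_j$ is supported in $|x|\le2t_j$, vanishes for $|x|\le t_j/2$ if $j\ge1$, and satisfies $|\pa_x^\alpha\pa_y^\beta f_j|\le C\ld^{-\ve}t_j^{b-|\alpha|}$.

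Let $F_j$ be the convolution in $x$ of $f_j$ with $1/(\pi\zeta)$. Then $\pa_{\bar\zeta}F_j=f_j$, and $F_j$ has the parity opposite to that of $f$. Put the $x$-derivatives on $f_j$ when $|x|\le4t_j$, and on the kernel otherwise. This gives
$$|\pa_x^\alpha\pa_y^\beta F_j|\le C\ld^{-\ve}t_j^{b+1+m}(t_j+|x|)^{-m-|\alpha|}$$
with $m=1$. If $f$ is odd, then $\int\pa_y^\beta f_j\,dx=0$, and the estimate also holds with $m=2$. We can thus always arrange that $b+1+m\ge0$, so that
\begin{equation}\label{Fj}
|\pa_x^\alpha\pa_y^\beta F_j|\le C\ld^{-\ve}(t_j+|x|)^{b+1-|\alpha|}.
\end{equation}
If $|\alpha|\ge b+1$, or $j=0$, or $|x|\ge t_j/4$, this implies
\begin{equation}\label{Fj2}
|\pa_x^\alpha\pa_y^\beta F_j|\le C\ld^{-\ve}R^{b+1-|\alpha|}.
\end{equation}

It remains to treat $b\ge0$ and $j\ge1$. Then $F_j$ is holomorphic for $|x|<t_j/2$, and we subtract from it its Taylor polynomial in $\zeta$ of degree $b$ at $0$. This changes neither $\pa_{\bar\zeta}F_j$ nor the parity. By \eqref{Fj}, the coefficient of $\zeta^i$ and its $y$-derivatives are bounded by $C\ld^{-\ve}t_j^{b+1-i}$. So \eqref{Fj2} remains true if $|x|\ge t_j/4$ or $|\alpha|\ge b+1$. In the remaining case it now follows from Taylor's formula and \eqref{Fj} with $|\alpha|=b+1$.

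Set $F=\sum_jF_j$. The logarithmic number of terms is absorbed by $\ld^{-\ve}$. The statement for $\pa_\zeta$ follows by conjugation. \qed

Identify $\R^3$ with $\C\times\R$, and let $\psi(z)=(2z,1-|z|^2)/(1+|z|^2)$ be the inverse stereographic projection. Define
$$P=\zeta^2+\ld,\qquad\Theta=|\zeta|^2+|P|^2,\qquad
\omega=\psi\Big(\zeta+\frac\ld\zeta\Big)=\frac{(2P\bar\zeta,\ |\zeta|^2-|P|^2)}{\Theta}.$$
Since $\Theta\in\cS^2$ and $\frac12R^2\le\Theta\le CR^2$, we have $\Theta^{-1}\in\cS^{-2}$ and $\omega\in\cS^0$. For $v\in\C$ put
$$\cE v=d\psi_{P/\zeta}\Big(\frac v{\zeta^2}\Big)=\frac2{\Theta^2}\big(\bar\zeta^2v-P^2\bar v,\ -2\,{\rm Re}(\bar P\bar\zeta v)\big).$$
The last expression is smooth also at $\zeta=0$. Thus $\cE:\C\to T_\omega\Sp^2$ is a real linear isomorphism, and
$$|\cE v|=\frac{2|v|}\Theta,\qquad\cE\in\cS^{-2},\qquad\cE^{-1}=\frac{\Theta^2}4\cE^T\in\cS^2 .$$
We have $d\omega=\cE\big((\zeta^2-\ld)d\zeta+\zeta\,d\ld\big)$. Together with the formula for $\omega$, this gives
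\begin{equation}\label{omega}
\nabla_y\omega\in\ld\cS^{-1},\qquad|\nabla^k\omega|\le C_kR^{-k}\quad(k\ge0).
\end{equation}

By a {\it field} we mean an $\R^3$-valued function $V$ with $V\cdot\omega=0$. Let $\iota={\rm diag}(-1,-1,1)$, so that $\omega(-x,y)=\iota\omega(x,y)$. A field is {\it symmetric} if $V(-x,y)=\iota V(x,y)$. By the formula for $\cE$, the field $\cE v$ is symmetric exactly when $v$ is odd in $x$.

Let $\PP=I-\omega\otimes\omega$. Each slice $\omega(\cdot,y)$ is holomorphic, hence harmonic, and the linearization of the two-dimensional tension field at this slice is
$$JV=\PP\Delta_xV+|\nabla_x\omega|^2V .$$

\begin{lemma}\label{jacobi}
We have
\begin{equation}\label{factor}
J(\cE v)=\cE\big(4\Theta^2\pa_\zeta(\Theta^{-2}\pa_{\bar\zeta}v)\big).
\end{equation}
If $a\ge-1$ and $G\in\ld\cS^a$ is a symmetric field, then there is a symmetric field $W\in\ld\cS^{a+2}$ with $JW-G\in\ld\cS^\infty$.
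\end{lemma}

\pf In the coordinate $z$, the tension field is $4\big(z_{\zeta\bar\zeta}-2\bar z(1+|z|^2)^{-1}z_\zeta z_{\bar\zeta}\big)$. Its linearization at a holomorphic map $z$ is
$$\dot z\mapsto4(1+|z|^2)^2\pa_\zeta\big((1+|z|^2)^{-2}\pa_{\bar\zeta}\dot z\big).$$
Inserting $1+|z|^2=\Theta/|\zeta|^2$ and $\dot z=v/\zeta^2$ gives \eqref{factor} for $\zeta\ne0$, and hence everywhere.

The function $f=\frac14\ld^{-1}\Theta^{-2}\cE^{-1}G$ is odd and belongs to $\cS^{a-2}$. Two applications of Lemma \ref{cauchy} give an even $F\in\cS^{a-1}$ and an odd $v\in\cS^{a+4}$ such that $\pa_\zeta F=f$ and $\pa_{\bar\zeta}v=\Theta^2F$ for $|x|\le1$. Put $W=\ld\cE v$. Then $JW-G$ belongs to $\ld\cS^a$ and vanishes for $|x|<1$, so it belongs to $\ld\cS^\infty$. \qed

We will also need that $-J$ is strongly positive on symmetric fields with small support.

\begin{lemma}\label{coercive}
Fix $y$, and let $D'=\{|x|<4\rho(y)\}$. Every symmetric field $W\in H^1_0(D')$ satisfies
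$$\int_{D'}\big(|\nabla_xW|^2-|\nabla_x\omega|^2|W|^2\big)\ge c\ld^{-1/3}\int_{D'}\big(|W|^2+\ld^2|\nabla_xW|^2\big).$$
\end{lemma}

\pf We may assume that $W=\cE v$ is smooth with compact support. Let $I$ be the left side and $f=\pa_{\bar\zeta}v$. By \eqref{factor},
$$I=-\int JW\cdot W=16\int\Theta^{-2}|f|^2,\qquad\int|W|^2=4\int\Theta^{-2}|v|^2 .$$
Since $f$ is even, Cauchy's formula expresses $R^{-2}v$ as the image of $R^{-2}f$ under the integral operator on $D'$ with kernel
$$k(\zeta,\eta)=\frac{R(\eta)^2}{2\pi R(\zeta)^2}\Big(\frac1{\zeta-\eta}+\frac1{\zeta+\eta}\Big)=\frac{R(\eta)^2}{\pi R(\zeta)^2}\,\frac{\zeta}{\zeta^2-\eta^2}.$$
Where $|\eta|\le2R(\zeta)$, we have $|k|\le C(|\zeta-\eta|^{-1}+|\zeta+\eta|^{-1})$. By Schur's test, this part has norm at most $C\rho$ on $L^2(D')$. Where $|\eta|>2R(\zeta)$, we have $|k|\le C/R(\zeta)$. This part has Hilbert--Schmidt norm at most $C\rho\,(\log(1/\ld))^{1/2}$. Hence
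$$\int|W|^2\le C\ld^{1/2}\log(1/\ld)\,I\le C\ld^{1/3}I .$$
Finally, $|\nabla_x\omega|\le C/\ld$ gives $\ld^2\int|\nabla_xW|^2\le\ld^2I+C\int|W|^2\le C\ld^{1/3}I$. \qed

\section{Approximate harmonic maps with smooth tension fields}

In this section we correct $\omega$ so that its tension field is $O(R^k)$ for every $k$. Let $\kappa$ be a smooth radial function on $\R^3$, constant near infinity, with $\kappa(V)=\sqrt{1-|V|^2}$ for $|V|\le\frac12$. For a field $V$ put
$$u_V=\kappa(V)\omega+V,\qquad\cN(V)=\PP\big(\Delta u_V+|\nabla u_V|^2u_V\big).$$
The operator $\cN$ takes symmetric fields to symmetric fields. Since $\PP\Delta_x\omega=0$,
\begin{equation}\label{N}
\cN(V)=\PP\Delta V+\kappa(V)\PP\Delta_y\omega+2\nabla(\kappa(V))\cdot\nabla\omega+|\nabla u_V|^2V .
\end{equation}
If $|V|\le\frac12$, then $u_V$ takes values in $\Sp^2$, and its tension field $\tau(u_V)=\Delta u_V+|\nabla u_V|^2u_V$ is orthogonal to $u_V$. Therefore
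\begin{equation}\label{tau}
\tau(u_V)=\cN(V)-\kappa(V)^{-1}(\cN(V)\cdot V)\,\omega .
\end{equation}

\begin{lemma}\label{linear}
Let $V\in\ld\cS^1$ be a field. The linearization of $\cN$ at $V$ has the form
\begin{equation}\label{DN}
D\cN(V)W=JW+\PP\Delta_yW+b_0W+b_1\nabla W,\qquad b_0\in\cS^0,\quad b_1\in\ld\cS^0 .
\end{equation}
Consequently, for every field $W\in\ld\cS^a$ with $a\ge1$,
\begin{equation}\label{gain}
\cN(V+W)-\cN(V)-JW\in\ld\cS^a .
\end{equation}
\end{lemma}

\pf Write $u=u_V$, $\dot\kappa=\kappa'(V)W$ and $\dot u=\dot\kappa\omega+W$. By \eqref{N}, the lower order part of \eqref{DN} is
$$\dot\kappa\,\PP\Delta_y\omega+2\nabla\dot\kappa\cdot\nabla\omega+2(\nabla u\cdot\nabla\dot u)V+(|\nabla u|^2-|\nabla_x\omega|^2)W .$$
We have $V,\kappa'(V),u-\omega\in\ld\cS^1$ and $\nabla\omega,\nabla u,\Delta_y\omega\in\cS^{-1}$. So in the first three terms, the coefficients of $\nabla W$ lie in $\ld\cS^0$ and those of $W$ lie in $\ld\cS^{-1}\subset\cS^0$. For the last term, \eqref{omega} gives
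$$|\nabla u|^2-|\nabla_x\omega|^2=|\nabla_y\omega|^2+\nabla(u+\omega)\cdot\nabla(u-\omega)\in\ld^2\cS^{-2}+\ld\cS^{-1}\subset\cS^0 .$$
This proves \eqref{DN}, with bounds on $b_0$ and $b_1$ that depend only on those for $V$. Applying it at $V+sW$ and integrating over $0\le s\le1$ gives \eqref{gain}. \qed

\begin{theorem}\label{formal}
There is a symmetric field $V\in\ld\cS^1$ such that $\cN(V)\in\ld\cS^\infty$.
\end{theorem}

\pf We first construct symmetric fields $V_j\in\ld\cS^1$ with $\cN(V_j)\in\ld\cS^{2j-1}$. By \eqref{omega} we can take $V_0=0$. Given $V_j$, Lemma \ref{jacobi} provides a symmetric $W_j\in\ld\cS^{2j+1}$ with $JW_j+\cN(V_j)\in\ld\cS^\infty$. By \eqref{gain}, the field $V_{j+1}=V_j+W_j$ satisfies $\cN(V_{j+1})\in\ld\cS^{2j+1}$.

Next we sum the corrections as in Borel's lemma. The functions $\chi(R/r)$ belong to $\cS^0$ uniformly in $r>0$, and they are supported in $R\le2r$. So there are numbers $r_j\in(0,\frac12]$, independent of the scale, such that
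$$\big|\pa_x^\alpha\pa_y^\beta\big(\chi(R/r_j)W_j\big)\big|\le2^{-j}\ld^{1-\frac1{j+1}}R^{2j-|\alpha|}\qquad\mbox{for }|\alpha|+|\beta|\le j .$$
Put $V=\sum_j\chi(R/r_j)W_j$. Since $(1-\chi(R/r_j))W_j\in\ld\cS^\infty$, we have $V-V_k\in\ld\cS^{2k}$ for each $k\ge1$. Thus $V\in\ld\cS^1$. As $J$ maps $\ld\cS^{2k}$ to $\ld\cS^{2k-2}$, \eqref{gain} shows that $\cN(V)\in\ld\cS^{2k-2}$ for every $k$. \qed

\section{Removal of the tension field near the bubbles}

Let $V$ be the field of Theorem \ref{formal}, and set
$$\cL=D\cN(V),\qquad\cT=\{(x,y):|x|<4\rho(y)\},\qquad[W]=(|W|^2+\ld^2|\nabla W|^2)^{1/2}.$$
On the tube $\cT$ we have $R\le5\ld^{1/4}$. Hence
\begin{equation}\label{tiny}
|\nabla^j\cN(V)|\le C_{j,k}\ld^k\quad\mbox{on }\cT,\qquad\mbox{for all }j,k .
\end{equation}
It is therefore enough to invert $\cL$ with the loss of a fixed power of $\ld$.

\begin{lemma}\label{inverse}
If $\ld_0$ is small, then for every bounded symmetric field $G$ on $\cT$ there is a unique symmetric field $W\in H^1_0(\cT)$ with $\cL W=G$. It belongs to $C^1(\overline\cT)$, and for every $k\ge0$,
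\begin{equation}\label{sup}
\sup_\cT\ld^{n-k}[W]\le C_k\sup_\cT\ld^{-k}|G| .
\end{equation}
\end{lemma}

\pf By \eqref{scale} and \eqref{DN}, $|b_0|+\ld^{-1}|b_1|+|\nabla\log\ld|^2\le C\ld^{-1/6}$. Applying Lemma \ref{coercive} on each slice, we find for symmetric fields $W\in H_0^1(\cT)$ that
$$-\int_\cT\cL W\cdot W\ge\int_\cT(c\ld^{-1/3}-C\ld^{-1/6})[W]^2\ge\int_\cT[W]^2,$$
provided $\ld_0$ is small. The Lax--Milgram theorem gives a unique symmetric $W$ that solves $\cL W=G$ when tested with symmetric fields. Since $\cL$ commutes with the symmetry, $W$ is a weak solution. Also $\int[W]^2\le\int|G|^2$.

Put $W_k=\ld^{-k}W$, and test the equation with $\ld^{-2k}W$. This gives
\begin{align*}
\int_\cT\big(|\nabla W_k|^2-|\nabla_x\omega|^2|W_k|^2\big)
&=\int_\cT k^2|\nabla\log\ld|^2|W_k|^2\\
&\quad+\int_\cT\ld^{-k}(b_0W+b_1\nabla W-G)\cdot W_k .
\end{align*}
By Lemma \ref{coercive} again,
$$\int_\cT\ld^{-1/3}[W_k]^2\le C_k\int_\cT\ld^{-1/6}[W_k]^2+C\int_\cT\ld^{-2k}|G|^2 .$$
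Where $C_k\ld^{1/6}\le\frac12$, the first term on the right is absorbed by the left side. Elsewhere $\ld$ has a positive lower bound depending only on $k$, and we use the unweighted estimate. Thus, with no further restriction on $\ld_0$,
\begin{equation}\label{L2}
\|\ld^{-k}W\|_{L^2(\cT)}\le C_k\|\ld^{-k}G\|_{L^2(\cT)} .
\end{equation}

Fix $X_0=(x_0,y_0)\in\overline\cT$, and let $B'$ be the ball of radius $\ld(y_0)$ about $X_0$. We may assume $|\nabla\ld|\le\frac12$, so that $\ld$ is comparable to $\ld(y_0)$ on $B'$. Since $W\cdot\omega=0$,
$$\Delta W=\PP\Delta W-(2\nabla\omega\cdot\nabla W+\Delta\omega\cdot W)\omega .$$
Rescale $B'$ to unit size. By \eqref{omega} and \eqref{DN}, the equation becomes a system with principal part $\Delta$ and uniformly bounded coefficients. The rescaled hypersurface $|x|=4\rho(y)$ is uniformly smooth, because $\ld\le\rho$ and the derivatives of $\rho$ are bounded. The interior and boundary $W^{2,p}$-estimates \cite[Chapter 9]{GT} now give
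$$[W](X_0)\le C\big(\ld(y_0)^{-n/2}\|W\|_{L^2(B'\cap\cT)}+\ld(y_0)^2\|G\|_{L^\infty(B'\cap\cT)}\big).$$
Together with \eqref{L2}, this proves \eqref{sup}. \qed

\begin{theorem}\label{exact}
If $\ld_0$ is small, then for each scale there is a smooth map $u:M\to\Sp^2$ such that
$$u-\omega\in\ld\cS^1,\qquad\tau(u)\in\ld\cS^\infty,\qquad\tau(u)=0\ \mbox{ for }|x|\le\rho(y).$$
\end{theorem}

\pf Let $\cQ(W)=\cN(V+W)-\cN(V)-\cL W$. By \eqref{N}, $\ld^2(\cN(V)-\PP\Delta V)$ is a fixed smooth function of the bounded quantities $V$, $\ld\nabla V$, $\omega$, $\ld\nabla\omega$ and $\ld^2\Delta_y\omega$. Hence, if $[W],[W']\le1$,
\begin{equation}\label{Q}
|\cQ(W)-\cQ(W')|\le C\ld^{-2}([W]+[W'])[W-W'] .
\end{equation}
Give the symmetric fields in $C^1(\overline\cT)$ the norm $\|W\|=\sup\ld^{-n-3}[W]$, and define
$$\Gamma(W)=-\cL^{-1}\big(\cN(V)+\cQ(W)\big).$$
We use \eqref{sup} with $k=2n+4$. By \eqref{tiny} and \eqref{Q}, we obtain $\|\Gamma(0)\|\le C\ld_0$, and $\Gamma$ has Lipschitz constant at most $C\ld_0$ on the unit ball. For small $\ld_0$ it has a fixed point $W$ in this ball, and $\cN(V+W)=0$ in $\cT$.

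If $[W]\le C\ld^k$ for some $k\ge n+3$, then \eqref{tiny}, \eqref{Q} and \eqref{sup} give $[W]\le C'\ld^{2k-2-n}\le C'\ld^{k+1}$. So $[W]\le C_k\ld^k$ for all $k$. On a rescaled ball $B'$ centered in $\{|x|\le3\rho\}$, the equation takes the form
$$\Delta W=\Psi(\cdot,W,\nabla W)-\ld(y_0)^2\cN(V),$$
where $\Psi$ is uniformly smooth and $\Psi(\cdot,0,0)=0$. Interior elliptic estimates and \eqref{tiny} then show that $|\nabla^jW|\le C_{j,k}\ld^k$ for $|x|\le3\rho$ and all $j,k$.

Since $\ld\le R$, it follows that $\chi(|x|/\rho)W\in\ld\cS^\infty$. Put $V'=V+\chi(|x|/\rho)W$. Then $V'\in\ld\cS^1$, $\cN(V')=0$ for $|x|\le\rho$, and $\cN(V')\in\ld\cS^\infty$ by \eqref{gain}. For small $\ld_0$ we have $|V'|\le\frac12$. By \eqref{tau}, the map $u=u_{V'}$ has the stated properties. \qed

To use these estimates, call a function {\it tempered} if each of its derivatives, including the function itself, is bounded by $CR^{-m}$ for some $C$ and $m$. Call it {\it negligible} if each derivative is bounded by $C_k\ld^{1/2}R^k$ for every $k$. The product of a negligible function and a tempered function is negligible. A negligible function has $C^j$-norm at most $C_j\max\ld^{1/2}$ for every $j$. By \eqref{omega} and Theorem \ref{exact},
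\begin{equation}\label{tempered}
u\mbox{ is tempered,\qquad and\qquad}\tau(u)\mbox{ is negligible.}
\end{equation}

\section{Energy concentration on a prescribed closed set}

Let $K\subset B\cap\R^{n-2}$ be compact, and regard it as a subset of $Y$. Choose a smooth function $\varrho:Y\to[0,1]$ with zero set $K$. Put $\ell=e^{-1/\varrho}$ outside $K$ and $\ell=0$ on $K$. Then $\ell$ is smooth, and outside $K$,
$$|\pa^\beta\ell|\le C_\beta\varrho^{-2|\beta|}\ell\le A_{\beta,\ve}\,\ell^{1-\ve}$$
for suitable constants $A_{\beta,\ve}\ge1$. We use these constants in \eqref{scale}. For $0<\delta\le\ld_0/2$, the functions
$$\ld_k=\delta\Big(\ell+\frac1k\Big),\qquad k=1,2,\dots,$$
are scales. Let $\omega_k$ and $u_k$ be the corresponding maps of Theorem \ref{exact}. We write $\nabla u\odot\nabla u$ for the matrix $(\pa_iu\cdot\pa_ju)$, and $\Pi$ for the orthogonal projection of $\R^n$ onto the $x$-plane.

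\begin{lemma}\label{limit}
A subsequence of $u_k$ converges, weakly in $H^1(M)$ and smoothly on compact subsets of $M\setminus K$, to a map $u$ with $\sing(u)=\pa K$. Moreover,
\begin{equation}\label{defect}
\nabla u_k\odot\nabla u_k\,dX\rightharpoonup\nabla u\odot\nabla u\,dX+4\pi\,\Pi\,\cH^{n-2}|_K
\end{equation}
as measures on $M$. If $\cH^{n-2}(K)=0$, the convergence is strong in $H^1(M)$.
\end{lemma}

\pf Each slice of $\omega_k$ is a rational map of degree two, so $\int_D\frac12|\nabla_x\omega_k|^2dx\le8\pi$. By \eqref{omega} and Theorem \ref{exact},
\begin{equation}\label{slice}
\int_D\big(|\nabla_y\omega_k|^2+|\nabla(u_k-\omega_k)|^2\big)dx\le C\ld_k(y).
\end{equation}
Hence $\int_D|\nabla u_k|^2dx$ is bounded uniformly in $k$ and $y$. On a compact subset of $M\setminus K$, the function $R$ has a positive lower bound independent of $k$. So \eqref{tempered} gives the asserted convergence. The limit satisfies
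\begin{equation}\label{limit-shape}
\Big|u-\psi\Big(\zeta+\frac{\delta\ell(y)}\zeta\Big)\Big|\le C\ell(y)^{1/2}\qquad\mbox{on }M\setminus K .
\end{equation}
Near an interior point of $K$ in $\R^{n-2}$, this says that $u=\psi(\zeta)$ a.e., so $u$ is smooth there. Let $y_0\in\pa K$. Then $u(x,y_0)\to\psi(0)$ as $x\to0$ with $x\ne0$, whereas $u(0,y)\to\psi(\infty)$ as $y\to y_0$ with $y\notin K$. Since $u$ is continuous on $M\setminus K$, no representative of $u$ is continuous at $(0,y_0)$. Thus $\sing(u)=\pa K$.

We prove \eqref{defect} slice by slice. If $y\notin K$, then $\nabla u_k\to\nabla u$ uniformly on $D\times\{y\}$. If $y\in K$, then $\ld_k(y)\to0$. The rational maps $\omega_k(\cdot,y)$ of degree two then converge to the map $\psi$ of degree one, smoothly on the Riemann sphere away from $0$. So their area measures concentrate exactly the mass $4\pi$ at $0$. By conformality, $\nabla_x\omega_k\odot\nabla_x\omega_k$ is the area density times $\Pi$. In view of \eqref{slice}, the measures $\nabla u_k\odot\nabla u_k\,dx$ on this slice converge to $\nabla u\odot\nabla u\,dx$ plus the mass $4\pi\Pi$ at $0$. Dominated convergence in $y$ proves \eqref{defect}. The last statement follows by taking the trace. \qed

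\section{Proof of Theorem \ref{main1}}

We cancel the remaining tension by a change of the metric of the domain.

\begin{lemma}\label{domain}
If $\ld_0$ is small, the map $u$ of Theorem \ref{exact} is harmonic with respect to a smooth metric $g$ on $\{|x|\le2\}\times Y$ that satisfies
$$\|g-g_{\rm flat}\|_{C^j}\le C_j\max\ld^{1/2}\qquad\mbox{for all }j .$$
\end{lemma}

\pf Write $\tau=\tau(u)$, and let $\top$ denote the component tangent to $\Sp^2$. We will find a negligible symmetric $2\times2$ matrix $a$ such that
\begin{equation}\label{a}
\sum_{i,j=1}^2\big(\pa_i(a^{ij}\pa_ju)\big)^\top=-\tau .
\end{equation}
This suffices. Extend $a$ by zero to an $n\times n$ matrix, and set
$$g=\det(I+a)^{1/(n-2)}(I+a)^{-1}.$$
Then $\sqrt{\det g}\,g^{-1}=I+a$, and \eqref{a} says that $(\Delta_gu)^\top=0$.

On $\{|x|\ge\rho/4\}$, the maps $\omega$ and $u$ stay away from $\psi(\infty)$, and $|x|$ is comparable to $R$. Since $\psi^{-1}(\omega)-\zeta=\ld/\zeta$ and $u-\omega\in\ld\cS^1$, the function
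$$\Phi=\zeta+\big(1-\chi(4|x|/\rho)\big)\big(\psi^{-1}(u)-\zeta\big)$$
satisfies $\Phi-\zeta\in\ld\cS^{-1}$. As $\Phi=\zeta$ for $|x|\le\rho/4$, we get
$$|\nabla_x(\Phi-\zeta)|\le C\ld^{3/4}\rho^{-2}=C\ld^{1/4}.$$
So for small $\ld_0$, the map $\Phi(\cdot,y)$ is a diffeomorphism of $D$ onto a set containing $\{|z|\le3\}$, and $0.9|x|\le|\Phi|\le1.1|x|$. Both $\Phi$ and its inverse are tempered. Composition with either one therefore preserves negligible functions.

Put $\hat u=\psi\circ\Phi$, so that $\hat u=u$ for $|x|\ge\rho/2$. The area Jacobian $\mu$ of $\hat u(\cdot,y)$ is tempered and bounded below. Since $\tau$ is supported in $|x|\ge\rho$, the formula $f\circ\hat u=-\tau/\mu$ defines, for each $y$, a tangent vector field $f$ on the cap $\psi(\{|z|\le3\})$. It is negligible as a function of $(z,y)$, and it vanishes for $|z|\le0.9\rho$.

We solve $\dv_{\Sp^2}T=f$ for a symmetric tensor $T$ on this cap. Use the polar coordinates $t=2\arctan|z|$, $\theta=\arg z$, and the orthonormal frame $e_1=\pa_t$, $e_2=(\sin t)^{-1}\pa_\theta$. For $T=T_1\,e_1\otimes e_1+T_2(e_1\otimes e_2+e_2\otimes e_1)$, we have
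$$\dv_{\Sp^2}T=\frac{\pa_t(T_1\sin t)+\pa_\theta T_2}{\sin t}\,e_1+\frac{\pa_t(T_2\sin^2t)}{\sin^2t}\,e_2 .$$
With $f=f_1e_1+f_2e_2$, a solution is
$$T_2=\frac1{\sin^2t}\int_0^tf_2\sin^2s\,ds,\qquad T_1=\frac1{\sin t}\int_0^t(f_1\sin s-\pa_\theta T_2)\,ds .$$
It vanishes for $|z|\le0.9\rho$. For a function with this support property, being negligible means that every derivative in $(t,\theta,y)$ is $O(\ld^{1/2}t^k)$ for every $k$. The two formulas preserve this condition, so $T$ is negligible.

Define $a$ for $|x|\le2$ by $a^{ij}\pa_i\hat u\otimes\pa_j\hat u=\mu\,T\circ\hat u$, with summation over $i,j=1,2$. Then $a$ is symmetric and negligible. For a tangent vector field $Z$ with compact support in $\hat u(\{|x|<2\},y)$, a change of variables gives
$$\int a^{ij}\pa_j\hat u\cdot\pa_i(Z\circ\hat u)\,dx=\int_{\Sp^2}\langle T,\nabla Z\rangle=-\int_{\Sp^2}f\cdot Z=\int\tau\cdot(Z\circ\hat u)\,dx .$$
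This is \eqref{a} with $\hat u$ in place of $u$. Both $a$ and $\tau$ vanish for $|x|\le0.8\rho$, and $\hat u=u$ for $|x|\ge\rho/2$. Hence \eqref{a} holds. \qed

\noindent{\bf Proof of Theorem \ref{main1}.}\quad Let $u_k\to u$ be as in Lemma \ref{limit}, and let $g_k$ be the metrics given by Lemma \ref{domain}. Then $\|g_k-g_{\rm flat}\|_{C^j}\le C_j\delta^{1/2}$, with $C_j$ independent of $k$ and $\delta$. A subsequence converges in $C^\infty(\overline B)$ to a metric $g$, which lies in the given neighborhood if $\delta$ is small.

Each $u_k$ is smooth and harmonic for $g_k$, so it satisfies \eqref{HM} and \eqref{stat} for that metric. Since $\cH^{n-2}(K)=0$, we have $u_k\to u$ strongly in $H^1$, and both identities pass to the limit. Thus $u:(B,g)\to\Sp^2$ is a stationary harmonic map. A null set has no interior, so $\sing(u)=\pa K=K$. \qed

\section{Proof of Theorem \ref{main2}}

We now keep the Euclidean metric on $B$ and make the graph of $u$ harmonic. Let $h_0$ be the product metric on $\mathbb T^n\times\Sp^2$.

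\begin{lemma}\label{target}
Let $u$ be as in Theorem \ref{exact}, with $\ld_0$ small. There is a smooth metric $h$ on $\mathbb T^n\times\Sp^2$ for which $X\mapsto(X,u(X))$ is harmonic on $\overline B$. The pull-back of $h$ by this map is $I+\sigma+\nabla u\odot\nabla u$, where
$$\|h-h_0\|_{C^j}+\|\sigma\|_{C^j}\le C_j\max\ld^{1/2}\qquad\mbox{for all }j .$$
\end{lemma}

\pf Let $\tau=\tau(u)$. On $\{|X|\le2\}$, let $T$ be the diagonal matrix determined by $\pa_iT_{ii}=-\tau\cdot\pa_iu$ and $T_{ii}=0$ on $\{X_i=0\}$, for each $i$. Put $\sigma=T-\frac{\tr T}{n-2}I$. Then $\sigma-\frac12(\tr\sigma)I=T$, so
\begin{equation}\label{sigma}
\sum_j\pa_j\sigma_{ij}=\tfrac12\pa_i\tr\sigma-\tau\cdot\pa_iu .
\end{equation}
For $(p,q)\in\mathbb T^n\times\Sp^2$ define
$$h=\sum_{i,j}H_{ij}\,dp_i\,dp_j+g_{\Sp^2},\qquad H(p,q)=I+\chi(|p|)\Big(\sigma(p)+\frac2n(\tau(p)\cdot q)I\Big).$$
By \eqref{tempered}, both $\tau$ and $\tau\cdot\nabla u$ are negligible. This gives the stated bounds, and $h$ is a metric for small $\ld_0$.

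A map $(p,q)$ is harmonic into this metric exactly when
$$\tau(q)=\frac12\sum_{j,l}(\nabla^{\Sp^2}_qH_{jl})\nabla p_j\cdot\nabla p_l,\qquad
\sum_j\dv(H_{ij}\nabla p_j)=\frac12\sum_{j,l}(\pa_{p_i}H_{jl})\nabla p_j\cdot\nabla p_l .$$
Take $p=X\in\overline B$ and $q=u(X)$. The first equation holds because $\tr H=n+\tr\sigma(p)+2\tau(p)\cdot q$. Since $\tau\cdot u=0$, we have $H(X,u(X))=I+\sigma(X)$ and $\pa_i\tau\cdot u=-\tau\cdot\pa_iu$. So the second equation is \eqref{sigma}. The formula for the pull-back follows as well. \qed

\noindent{\bf Proof of Theorem \ref{main2}.}\quad Let $u_k\to u$ be as in Lemma \ref{limit}, and let $h_k,\sigma_k$ be given by Lemma \ref{target}. After passing to a subsequence and relabeling, $h_k\to h_\infty$ and $\sigma_k\to\sigma_\infty$ smoothly, and
$$\|h_k-h_\infty\|_{C^k}\le\delta\,2^{-k^2}.$$
We use one more circle to put all these metrics on a single manifold. Choose $\varphi\in C_c^\infty((\frac34,\frac32))$ with $0\le\varphi\le1$ and $\varphi=1$ near $1$. On $N=\mathbb T^1\times\mathbb T^n\times\Sp^2$ set
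$$h=dt^2+h_\infty+\sum_{k\ge1}\varphi(2^kt)(h_k-h_\infty).$$
The terms of the sum have disjoint supports, and the $k$-th term has $C^j$-norm at most $C_j2^{jk}\|h_k-h_\infty\|_{C^j}$. So $h$ is a smooth metric, and its $C^j$-distance from the product metric is at most $C_j\delta^{1/2}$. It lies in the given neighborhood if $\delta$ is small.

Near $t=2^{-k}$ we have $h=dt^2+h_k$. Hence
$$U_k(X)=(2^{-k},X,u_k(X))$$
is a smooth harmonic map into $(N,h)$. By Lemma \ref{limit}, these maps converge in the stated sense to $U=(0,X,u)$, and (ii) holds. The map $U$ belongs to $H^1$ and is smooth and harmonic for $x\ne0$. The plane $\{x=0\}$ has zero capacity, so multiplying test functions by logarithmic cutoffs in $|x|$ shows that $U$ is weakly harmonic in $B$.

By Lemma \ref{target} and \eqref{defect},
$$U_k^*h\,dX\rightharpoonup U^*h\,dX+4\pi\,\Pi\,\cH^{n-2}|_K .$$
Taking half the trace gives (i). Passing to the limit in \eqref{stat} for $U_k$ gives
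$$\int_B\big\langle\tfrac12|dU|^2I-U^*h,\nabla Z\big\rangle\,dX=-4\pi\int_K\sum_{i=3}^n\pa_iZ_i\,d\cH^{n-2}$$
for all $Z\in C_c^\infty(B,\R^n)$. If $\cH^{n-2}(K)=0$, the right side vanishes and $U$ is stationary. Otherwise choose $Z$ equal to $(0,y)$ near $K$. The right side is then $-4\pi(n-2)\cH^{n-2}(K)\ne0$, so $U$ is not stationary. This proves (iii). \qed

\end{document}
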